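# The selection principle for Fleming–Viot particle systems: a general theorem, the rate, and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** A killed Markov process on a non-compact space often has a continuum of quasi-stationary distributions (QSDs). The stationary Fleming–Viot system is expected to select the minimal one. We prove this for every irreducible chain with bounded rates that has a QSD and whose absorption time diverges at infinity. No Lyapunov function, mixing or Yaglom limit is assumed. The proof also covers several classes with unbounded rates, multidimensional diffusions with hard killing, and the non-failable algorithm of Oçafrain and Villemonais. For random walks we prove the Brunet–Derrida correction to the killing rate, with its constant. Finally, we show that selection can fail with unbounded rates, even when the minimal QSD is unique.

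## 1. Introduction

Let $X$ be a Markov process on a locally compact separable metric space $E$, killed at time $\tau$. In continuous time, $X$ is right-continuous and strong Markov. Write $P_tf(x)=\mathbb E_x[f(X_t);t<\tau]$ and $P=P_1$. The notation $x\to\infty$ means that $x$ leaves every compact subset of $E$.

We say that $X$ has *decay rate* $\lambda_0$ if, for every $x$, the series $\sum_n e^{\lambda n}P^n1(x)$ converges for $\lambda<\lambda_0$ and diverges for $\lambda>\lambda_0$. A QSD is a probability measure $\nu$ with $\nu P_t=e^{-\lambda t}\nu$ for all $t$ and some $\lambda>0$. Necessarily $\lambda\le\lambda_0$. The QSD is *minimal* if $\lambda=\lambda_0$, and $\mathcal Q$ denotes the set of minimal QSDs.

In the **Fleming–Viot (FV) system** [1], $N$ particles $\xi^1,\dots,\xi^N$ move as independent copies of $X$. A killed particle is reborn at the position of one of the other $N-1$, chosen uniformly.

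The **non-failable algorithm** [2] is its discrete-time counterpart. At the start of a time step, all particles are unflagged. A uniformly chosen unflagged particle attempts a transition. If it survives, it is flagged. Otherwise it copies the position and flag of another uniformly chosen particle. This is repeated until all particles are flagged.

For both systems, $m^N_t$ is the empirical measure and $J_t$ is the number of rebirths up to time $t$.

### Previous results

Oçafrain and Villemonais [2] prove long-time convergence under a uniform mixing condition, which forces the QSD to be unique. The QSD is also unique for Brownian motion in a bounded domain, where sharp time-uniform estimates are now available [3].

When there are many QSDs, the FV system is conjectured to be ergodic and to select the minimal one. See [4], and [5, Conjecture 3.2], where the conjecture is phrased for Yaglom limits. To my knowledge, the best results are as follows.

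- Selection has been proved for subcritical Galton–Watson processes with an exponential moment [6], and for certain age-structured branching processes [7].
- It holds for birth–death chains [8] and softly killed processes [9] under Lyapunov conditions.
- Tough [10] proved it for Brownian motion with constant drift on the half-line, where such conditions fail. His proof uses the explicit domain of attraction of the minimal QSD.

Tough records that the problem is open even for the biased nearest-neighbour walk. For that walk, ergodicity for large $N$ is proved in [4], and numerical evidence for selection is given in [11]. A non-rigorous cut-off calculation by Brunet and Derrida [12] predicts a correction of order $(\log N)^{-2}$ to the killing rate. Corrections of this type are theorems for certain travelling fronts [13, 14].

### New results

A *chain* will mean an irreducible, non-explosive, continuous-time Markov chain on a countably infinite set, with jump rates $q(x,y)$ and bounded killing rate $\kappa$. It has a finite decay rate. Consider the condition

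$$\lim_{x\to\infty}\mathbb P_x(\tau\le t)=0\quad\text{for every }t.\tag{R}$$

This is the classical setting of Ferrari, Kesten, Martínez and Picco [15], in which a QSD exists if and only if $\lambda_0>0$.

**Theorem 1.** *Let $X$ be a chain satisfying (R), with $\lambda_0>0$. The FV system is positive recurrent for every $N\ge2$. Its stationary empirical measures $m^N$ are tight, and*
$$\lambda_N:=\mathbb E\,m^N(\kappa)\longrightarrow\lambda_0 .$$
*Moreover, $\operatorname{dist}_{TV}(m^N,\mathcal Q)\to0$ in probability in each of the following cases:*

*(a) the jump rates $\sum_{y\neq x}q(x,y)$ are bounded;*

*(b) $X$ is $\lambda_0$-recurrent, that is, $\int_0^\infty e^{\lambda_0t}P_t(x,x)\,dt=\infty$;*

*(c) $X$ is a birth–death chain on $\{1,2,\dots\}$ killed only from $1$, or a subcritical Markov branching process killed at extinction.*

*In cases (b) and (c), $\mathcal Q$ is a single point.*

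For general state spaces we use three assumptions.

- **(A1)** $P$ preserves $C_b(E)$ and $C_0(E)$.
- **(A2)** $X$ has a decay rate $\lambda_0\in(0,\infty)$.
- **(A3)** For some integer $T\ge1$ and some $\beta<\lambda_0$,
$$\liminf_{x\to\infty}\big[P^{T+1}1(x)-e^{-\beta T}P1(x)\big]\ge0 .$$

Assumption (A3) says that killing at infinity is slower than $\lambda_0$. It cannot simply be dropped: simple random walk on $\mathbb Z$ killed at a constant rate has no QSD.

**Theorem 2.** *Assume (A1)–(A3), and consider one of the following systems:*

*(i) the FV system of a pure jump process with bounded jump and killing rates;*

*(ii) the FV system of a uniformly elliptic diffusion with $C_b^\infty$ coefficients, killed on the boundary of a uniformly smooth, possibly unbounded domain $E\subset\mathbb R^d$;*

*(iii) the non-failable algorithm for a kernel with $\inf P1>0$ and $P^{a+1}\ge cP^a$, for some integer $a\ge0$ and some $c>0$.*

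*Then $\mathcal Q\neq\emptyset$ and, for the Prokhorov distance,*
$$\lim_{N\to\infty}\ \sup_{\xi_0\in E^N}\ \limsup_{n\to\infty}\ \frac1n\sum_{k<n}\mathbb E_{\xi_0}\operatorname{dist}(m_k^N,\mathcal Q)=0 .$$
*In particular, $\operatorname{dist}(m^N,\mathcal Q)\to0$ in probability under any sequence of stationary laws.*

Here "uniformly smooth" means that the boundary has graph charts of a fixed size with uniform bounds on each derivative. In case (ii), (A1) is automatic. If the boundary is compact, as for half-lines and exterior domains, then (A3) holds with $\beta=0$.

For the next result, take a random walk on $\mathbb Z$ with jump rates $a_j$, $|j|\le r$, and negative mean. Kill it on entering $\{x\le0\}$, and assume it is irreducible on $\{1,2,\dots\}$. Let $\theta>0$ minimise $\Lambda(z)=\sum_ja_j(e^{zj}-1)$, and put $\sigma^2=\Lambda''(\theta)$.

**Theorem 3.** *For this walk, $\lambda_0=-\Lambda(\theta)$ and*
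$$\lambda_N=\lambda_0+\frac{\pi^2\sigma^2\theta^2+o(1)}{2(\log N)^2}.$$

**Theorem 4.** *There is a chain satisfying (R), killed from a single state and having a unique minimal QSD $\nu$, for which $m^N$ does not converge to $\nu$ in probability.*

Two questions remain open. When $\mathcal Q$ has several elements, we do not determine which are selected. Also, we do not claim that the chain of Theorem 4 has a Yaglom limit, so it does not decide the Yaglom formulation in [5].

**Method.** We take from Tough [10] the idea of bounding the particles' killing rate below by $\lambda_0$ and comparing this with the rate of a limit. In place of knowledge of a domain of attraction, we use a general compactness argument (Section 2) and rigidity results for the conditioned evolution (Section 3). The time-shift idea in Lemma 6 comes from the study of positive solutions of the heat equation [16].

We will use the following fact.

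**(F)** *If real random variables $F_0,F_1$ have the same law and $\mathbb E(F_1-F_0)^-<\infty$, then $F_1-F_0$ is integrable and has mean zero.*

To prove it, truncate both variables at $\pm K$ and apply monotone convergence to the positive and negative parts of the difference.

## 2. Limits of unbiased particle schemes

Assume (A1)–(A3), and let $\Theta\mu=\mu P/\mu P1$. Call a random probability measure $\mu$ **critical** if $\Theta\mu$ has the same law as $\mu$ and $-n^{-1}\log\mu P^n1\to\lambda_0$ almost surely. Since $\mu P^n1=\prod_{k<n}(\Theta^k\mu)P1$, Birkhoff's theorem then gives

$$\mathbb E[-\log\mu P1]=\lambda_0.\tag{1}$$

A **scheme** consists, for each large $N$, of adapted random probability measures $m_k^N$ and weights $W_k^N\in(0,1]$. The measure $m_0^N$ is deterministic and finitely supported. For bounded measurable $f$, put
$$\Delta_k^Nf=W^N_{k+1}m^N_{k+1}f-m^N_kPf.$$
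We require:

- **(S1)** $\mathbb E[\Delta_k^Nf\mid\mathcal F_k]=0$.
- **(S2)** $\mathbb E|\Delta_k^Nf|\le\varepsilon_N\|f\|_\infty$, where $\varepsilon_N\to0$.
- **(S3)** $\limsup_n n^{-1}\sum_{k=1}^n\mathbb E|\log W_k^N|^p\le C$, with $p>1$ and $C$ independent of $N$.

**Proposition 5.** *For every scheme there are integers $\bar n_N$ with the following property. Let $n_N\ge\bar n_N$, and let $U$ be independent and uniform on $\{0,\dots,n_N-1\}$. Then every subsequence of $(m_U^N)$ has a further subsequence converging in law, for the weak topology, to a critical measure. Moreover, $\mathbb E[-\log W^N_{U+1}]\to\lambda_0$.*

**Proof.** *Step 1: the lower bound.* By (S1), $\mathbb E[W_1^N\cdots W_n^N]=m_0^NP^n1$. Jensen's inequality and (A2) give

$$\liminf_n\frac1n\sum_{k=1}^n\mathbb E[-\log W_k^N]\ge\lambda_0.\tag{2}$$

Choose $\bar n_N\ge N$ such that every $n_N\ge\bar n_N$ satisfies

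$$\mathbb E[-\log W^N_{U+1}]\ge\lambda_0-1/N,\qquad \mathbb E|\log W^N_{U+1}|^p\le C+1.\tag{3}$$

*Step 2: a compactification.* Let $\mathcal M$ be the compact space of subprobability measures with the vague topology. For a probability measure $\mu$, put $\iota\mu=(\mu,(\mu P^k1)_{k\ge0})$. Let $\mathcal K$ be the closure of the range of $\iota$ in $\mathcal M\times[0,1]^{\{0,1,\dots\}}$.

For $z=(\mu,s)\in\mathcal K$, we have $s_0=1$ and, by lower semicontinuity, $d_k:=s_k-\mu P^k1\ge0$. We claim that

$$d_{k+T}\ge e^{-\beta T}d_k\qquad(k\ge1).\tag{4}$$

Indeed, the function $g=P^{T+1}1-e^{-\beta T}P1$ has $g^-\in C_0$ by (A3). By (A1), $P^{k-1}g$ is a nonnegative continuous function minus a function in $C_0$. Its integral is therefore vaguely lower semicontinuous. Hence $s_{k+T}-e^{-\beta T}s_k\ge\mu P^{k-1}g$, which is (4).

*Step 3: passing to the limit.* Along a subsequence, $(\iota m_U^N,\iota m^N_{U+1},W^N_{U+1})$ converges in law to some $(z,z',W)$. Since $n_N\to\infty$, the variables $z=(\mu,s)$ and $z'=(\mu',s')$ have the same law. By (3), $W>0$ almost surely and

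$$\lambda_0\le\lim\mathbb E[-\log W^N_{U+1}]=\mathbb E[-\log W]<\infty.$$

Apply (S2) to a countable dense subset of $C_0$ and to the functions $P^k1$. This gives $W\mu'=\mu P$ and $Ws_k'=s_{k+1}$ almost surely. Thus $W=s_1$, and the law of $z$ is invariant under
$$(\mu,s)\mapsto\big(\mu P/s_1,\ (s_{k+1}/s_1)_k\big).$$
By Birkhoff's theorem, $\ell=\lim_n(-n^{-1}\log s_n)$ exists almost surely, and $\mathbb E\ell=\mathbb E[-\log W]\ge\lambda_0$.

*Step 4: the upper bound.* If $\mu\ne0$, then $s_n\ge\mu P^n1$ and (A2) give $\ell\le\lambda_0$. If $d_1>0$, then (4) gives $\ell\le\beta<\lambda_0$. At least one of these cases occurs, because $\mu P1+d_1=s_1>0$.

Since $\mathbb E\ell\ge\lambda_0$, we conclude that $\ell=\lambda_0$ and $d_1=0$ almost surely. Then $1-\mu'(E)=d_1/s_1=0$, so also $\mu(E)=1$ almost surely. The vague and weak topologies agree on probability measures. Hence $z=\iota\mu$, the convergence holds for the weak topology, and $\mu$ is critical. Finally, $\mathbb E[-\log W]=\mathbb E\ell=\lambda_0$. ∎

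## 3. When critical measures are minimal QSDs

An *eternal solution* is a family of finite nonnegative measures $u_t$, indexed by all positive and negative times, with $u_tP_s=u_{t+s}$ for $s\geq0$. Write $|u_t|=u_t(E)$.

A critical $\mu$ extends to a stationary sequence $(\mu_n)_{n\in\mathbb Z}$ with $\mu_0=\mu$ and $\mu_{n+1}=\Theta\mu_n$. Put $u_n=c_n\mu_n$, where $c_0=1$ and $c_{n+1}=c_n\,\mu_nP1$. In continuous time, also put $u_t=u_nP_{t-n}$ for $t\ge n$. This is the random eternal solution associated with $\mu$.

Consider the following Harnack property.

**(H)** For every time $s>0$ there is $c>0$ such that all eternal solutions satisfy $u_t\ge c\,u_{t-s}$ for all $t$.

**Lemma 6.** *Under (H), every critical measure belongs to $\mathcal Q$ almost surely.*

**Proof.** Take $s=1/l$ with $l$ a positive integer; in discrete time take $l=1$. Define $(\mathsf Su)_t=c\,u_{t-s}$. By (H), both $\mathsf S$ and $I-\mathsf S$ preserve the cone of eternal solutions. Therefore $(I-\mathsf S)^j\mathsf S^ku\ge0$ for all $j,k\ge0$.

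By Hausdorff's moment theorem, for every $t$ and Borel set $A$ there is a unique finite positive measure $\chi_{t,A}$ on $[0,1]$ such that

$$c^ku_{t-ks}(A)=\int y^k\,\chi_{t,A}(dy)\qquad(k\ge0).$$

Uniqueness gives $\chi_{t,A}+\chi_{t,E\setminus A}=\chi_{t,E}$.

Apply this to the solution associated with $\mu$. Cauchy–Schwarz, applied to the moments of orders $0,l,2l$, gives $|u_{n-1}|^2\le|u_n||u_{n-2}|$. So the stationary sequence $\mu_nP1=|u_{n+1}|/|u_n|$ is nondecreasing. It is therefore almost surely constant in $n$, and criticality identifies the constant as $e^{-\lambda_0}$.

It follows that $y^l$ has variance zero under the probability measure $\chi_{0,E}$. Thus $\chi_{0,E}$, and hence every $\chi_{0,A}$, is concentrated at $ce^{\lambda_0s}$. We obtain $u_{-s}=e^{\lambda_0s}\mu$, so $\mu P_s=e^{-\lambda_0s}\mu$. In continuous time this holds for every $l$, and right-continuity extends it to all times. ∎

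**Lemma 7.** *For a $\lambda_0$-recurrent chain there is at most one critical law, and it is a point mass at a minimal QSD.*

**Proof.** All entries of $P$ are positive. Fix a state $o$ and put
$$Y=\log\frac{u_1(o)}{u_0(o)}=\log\mu_0P1+\log\mu_1(o)-\log\mu_0(o).$$
We have $Y\ge\log P(o,o)$. By (F) and (1), $Y$ is integrable with mean $-\lambda_0$. The bounds $P(o,x)u_{-1}(o)\le u_0(x)\le u_1(o)/P(x,o)$ show that
$$v(x)=\exp\mathbb E\log\frac{\mu(x)}{\mu(o)}$$
is positive and finite.

For each $y$, the numbers $\pi_y(x)=u_0(x)P(x,y)/u_1(y)$ form a random probability vector in $x$. By stationarity and Jensen's inequality,

$$e^{\lambda_0}\frac{v(x)P(x,y)}{v(y)}=\exp\mathbb E\log\pi_y(x)\le\mathbb E\,\pi_y(x).\tag{5}$$

Summing over $x$ gives $w:=v-e^{\lambda_0}vP\ge0$. Iterating gives $v(y)\ge w(y)\sum_ne^{\lambda_0n}P^n(y,y)$. The series diverges by recurrence, so $w=0$.

Thus equality holds in (5), and every $\pi_y(x)$ is deterministic. So $\mu$ is deterministic, and $\mu P=e^{-\lambda_0}\mu$.

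A mixture of critical laws is critical, so there is at most one critical law. The normalisation of $\mu P_t$ is also critical, and therefore equals $\mu$. Hence $\mu\in\mathcal Q$. ∎

**Lemma 8.** *The conclusion of Lemma 7 also holds in case (c) of Theorem 1.*

**Proof.** In both models, downward jumps have size one and $-\partial_tP_t1(x)=\kappa(1)P_t(x,1)$. We first check that

$$\frac{P_t(x,1)}{P_t1(x)}\le\frac{P_t(1,1)}{P_t1(1)}.\tag{6}$$

For birth–death chains, sum the Karlin–McGregor inequality [17]
$$P_t(x,1)P_t(1,y)\le P_t(1,1)P_t(x,y)$$
over $y$. For branching processes, $P_t1(x)=1-(1-a)^x$ with $a=P_t1(1)$. Differentiating in $t$ shows that the ratio of the two sides of (6) is $xa(1-a)^{x-1}/(1-(1-a)^x)\le1$.

Using $u_s=u_{s-t}P_t$, (6) and (A2), we get
$$-\frac d{ds}\log|u_s|=\frac{\kappa(1)u_s(\{1\})}{|u_s|}\le\inf_{t>0}\Big(-\frac d{dt}\log P_t1(1)\Big)\le\lambda_0 .$$
By (1), stationarity and continuity, equality holds almost surely for all $s$. Hence $u_s(\{1\})=\lambda_0e^{-\lambda_0s}/\kappa(1)$.

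The forward equation at $y$ determines $u_s(\{y+1\})$ from the coordinates $1,\dots,y$. By induction, every coordinate is $e^{-\lambda_0s}$ times a constant determined by the chain. ∎

Every element of $\mathcal Q$ is critical, so Lemmas 7 and 8 also give uniqueness of the minimal QSD.

## 4. Proofs of Theorems 1 and 2

For either particle system, put $Z_t=(1-1/N)^{J_t}$ and $W_k^N=Z_k/Z_{k-1}$. Then $|\log W_k^N|\le2(J_k-J_{k-1})/N$. The following martingale is due to Villemonais [18].

**Lemma 9.** *If deaths are never simultaneous and $J_t<\infty$ almost surely, then (S1) and (S2) hold with $\varepsilon_N=\sqrt{2/N}$.*

**Proof.** It suffices to treat the first time step, with $\|f\|_\infty\le1$. Give particle $i$ the value $\phi_i=P_{1-t}f(\xi_t^i)$. For the algorithm, use $Pf(\xi^i)$ when it is unflagged and $f(\xi^i)$ when it is flagged. Set the value to zero at death. Along each life, the value is a martingale bounded by $1$, and distinct lives give orthogonal martingales.

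A rebirth multiplies $\sum_i\phi_i$ by $N/(N-1)$ in conditional mean, which the jump of $Z$ cancels. So $ZN^{-1}\sum_i\phi_i$ is a bounded martingale. This is (S1).

Each initial life contributes at most $N^{-2}$ to its variance. The $j$th rebirth and the life it starts each contribute at most $N^{-2}(1-1/N)^{2j}$. The sum is at most $2/N$. ∎

**Lemma 10.** *In the three cases of Theorem 2, and for every chain, $J_t$ is finite and (S3) holds for large $N$.*

**Proof.** If the killing rate is bounded, $J_k-J_{k-1}$ is dominated by a Poisson variable of mean $N\|\kappa\|_\infty$. For the algorithm, it is dominated by a sum of $N$ geometric variables with success probability $\inf P1$. In these cases (S3) holds with $p=2$.

Now consider a diffusion with generator $\mathcal A$. Let $\psi$ be the square of a smoothly truncated distance to the boundary. Uniform smoothness and ellipticity give
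$$0<\psi\le1,\qquad |\mathcal A\psi|\le C,\qquad \mathcal A\psi\ge c-C\psi,\qquad|\nabla\psi|^2\le C\psi .$$
Put $\varrho_t=m_t^N(\psi)$ and
$$G_t=\frac1{N-1}\int_0^t\varrho_{s-}\,dJ_s,\qquad I_t=\frac1N\int_0^t\frac{dJ_s}{\varrho_{s-}} .$$

Between rebirths, Itô's formula bounds the drift of $1/\varrho$ by $-(c-C/N)\varrho^{-2}+C\varrho^{-1}$. For large $N$, this is at most a constant $C'$.

At a rebirth, $\varrho$ increases by at most $\varrho_-$, with conditional mean $\varrho_-/(N-1)$. So $1/\varrho$ decreases in conditional mean by at least $1/(2N\varrho_-)$. Localisation gives
$$\mathbb EI_t\le2/\varrho_0+2C't.$$
Since $J_t\le NI_t$, there is no explosion.

Write $\Delta$ for an increment over $[k-1,k]$. The process $\varrho_t-G_t-\int_0^tm_s^N(\mathcal A\psi)\,ds$ is a martingale, so $\mathbb E\Delta G\le C$. Its continuous part has bounded variance on a unit interval. At a rebirth, its conditional variance is at most the jump of $G$. Hence $\mathbb E(\Delta G)^2\le C$.

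The Cauchy–Schwarz and Young inequalities give
$$(\Delta J/N)^{4/3}\le(\Delta G\,\Delta I)^{2/3}\le\tfrac13(\Delta G)^2+\tfrac23\Delta I .$$
Averaging over $k$ proves (S3) with $p=4/3$. ∎

**Proof of Theorem 2.** We check (H). In case (i), $P_s\ge e^{-Ks}I$, where $K$ bounds the total rate. In case (iii), $u_t=u_{t-a-1}P^{a+1}\ge c\,u_{t-1}$.

In case (ii), an eternal solution has a smooth nonnegative density $u(t,y)$. It solves $\partial_tu=\mathcal A^*u$ and vanishes on the boundary. We use the parabolic Carleson estimate [19, 20]: in a small boundary cylinder, such a solution is bounded by a constant times its value at a later interior point of comparable scale.

Fix $s$ and a small $\delta_0>0$. Put $\delta(y)=\min(\delta_0,\operatorname{dist}(y,\partial E))$. Let $y^*=y$ if $\delta(y)=\delta_0$. Otherwise let $y^*$ be the point at depth $\delta_0$ on the normal through $y$. The Carleson estimate, the boundary gradient estimate and the interior Harnack inequality give
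$$u(t-s,y)\le C\,\delta(y)\,u(t-s/2,y^*).$$
The interior Harnack inequality and Hopf's barrier give
$$u(t,y)\ge c\,\delta(y)\,u(t-s/2,y^*).$$
These estimates are local, and our hypotheses make their constants independent of $t$, $y$ and $u$. This proves (H).

By Lemmas 9 and 10, any sequence of initial configurations defines a scheme. Proposition 5 and Lemma 6 show that $\mathcal Q\ne\emptyset$ and that $\mathbb E\operatorname{dist}(m_U^N,\mathcal Q)\to0$ whenever $n_N\ge\bar n_N$. Since the initial configurations and the $n_N\ge\bar n_N$ are arbitrary, this is the stated limit. The assertion about stationary laws follows by integrating over $\xi_0$ and using the reverse Fatou lemma. ∎

The next estimate shows that a single particle that is unlikely to die limits the number of rebirths in the whole system.

**Lemma 11.** *For the FV system of a chain, and all $t,y\ge0$,*
$$\mathbb P_\xi\big(J_t\ge N(y+\log N)\big)\le e\Big(e^{-y}+\min_i\mathbb P_{\xi^i}(\tau\le t)\Big).$$

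**Proof.** Put $b=e^y$ and $a_s=bZ_s/(1+bZ_s)$. For $s\le t$, let $g_i=P_{t-s}1(\xi_s^i)$, set to zero at death. Define
$$\Pi_s=\prod_i(1-a_sg_i).$$
Up to and including the next death, $\Pi$ is a product of independent bounded martingales.

At the ensuing rebirth, $a$ changes to $a'$, where $a-a'=a'(1-a)/(N-1)$. For each surviving particle $j$,
$$\frac{1-a'g_j}{1-ag_j}\le1+\frac{a'g_j}{N-1}.$$
Let $\bar g$ be the average of $g_j$ over the survivors. In conditional mean, the rebirth multiplies $\Pi$ by at most $e^{a'\bar g}(1-a'\bar g)\le1$. So $\Pi$ is a supermartingale, and
$$\mathbb E(1+bZ_t)^{-N}=\mathbb E\Pi_t\le\Pi_0\le e^{-y}+\min_i\mathbb P_{\xi^i}(\tau\le t).$$
On the event in the statement, $bZ_t\le1/N$, so $(1+bZ_t)^{-N}\ge e^{-1}$. ∎

**Proof of Theorem 1.** Condition (R) gives (A3) with $\beta=0$. It also gives (A1), because $P(x,y)\mathbb P_y(\tau\le1)\le\mathbb P_x(\tau\le2)$. By Lemmas 9 and 10, the FV system is a scheme.

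For fixed $N$, the system is an irreducible non-explosive Markov chain. Suppose it is not positive recurrent. Then $\xi_s$ leaves every finite set in probability. By (R), $\min_i\mathbb P_{\xi_s^i}(\tau\le t)\to0$ in probability as $s\to\infty$.

For $t\ge1$, Poisson domination gives $\|J_{s+t}-J_s\|_2\le C_Nt$. Lemma 11 with $y=\log t$ and Cauchy–Schwarz then yield
$$\limsup_{s\to\infty}\mathbb E(J_{s+t}-J_s)\le N\log(Nt)+C_N\sqrt{et}.$$
Since $t$ is arbitrary, $\mathbb EJ_s/s\to0$. This contradicts (2), so the system is positive recurrent.

Now take $n_N$ so large that the law of $\xi_U$ is within $1/N$ of the stationary law in total variation. Then $\mathbb E[-\log W_{U+1}^N]=\lambda_N+O(1/N)$. Proposition 5 gives tightness, $\lambda_N\to\lambda_0$, and criticality of every limit point.

Apply Lemma 6, 7 or 8 in cases (a), (b) or (c), respectively. On a countable space, weak convergence of probability measures is convergence in total variation. ∎

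## 5. The Brunet–Derrida correction

In this section and the next, the FV system is stationary, with generator $\mathcal L$, and $m=m^N$. We write $\sum\text{rate}\cdot(\cdots)$ for a sum over its possible transitions. By Dynkin's formula and (F),

$$\mathbb E\,\mathcal LF=0\quad\text{whenever}\quad\sum\text{rate}\cdot|\Delta F|\ \text{ is bounded.}\tag{7}$$

Let $Qg(x)=\sum_yq(x,y)(g(y)-g(x))-\kappa(x)g(x)$. For $g>0$, put $S=\sum_ig(\xi^i)$. Then
$$\mathcal LS=\sum_iQg(\xi^i)+\sum_i\kappa(\xi^i)\frac{S-g(\xi^i)}{N-1}.$$
With $\varphi(v)=v-\log(1+v)\ge0$, it follows that

$$\mathcal L\log S=\frac{m(Qg)}{m(g)}+m(\kappa)-R_g+O(1/N),\qquad R_g=\sum\text{rate}\cdot\varphi(\Delta S/S).\tag{8}$$

The error is at most $\|\kappa\|_\infty/(N-1)$ in absolute value.

**Proof of Theorem 3.** Every test function below satisfies $g(x)\le Kg(y)$ whenever $x\le y+r$, with $K$ independent of $N$. Put $w_g=\max_ig(\xi^i)/S$. Only particles in $\{1,\dots,r\}$ can die, so every transition satisfies $S+\Delta S\ge S/K$ and $|\Delta S|\le Kw_gS$. Also $\sum\text{rate}\cdot|\Delta S|\le CS$. Thus (7) applies to Lipschitz functions of $\log S$, and

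$$0\le R_g\le Cw_g.\tag{9}$$

*Step 1: the upper bound.* Let $L$ be a large integer and $\omega=\pi/L$. We have $\omega^{-1}\operatorname{Im}\Lambda(\alpha+i\omega)=\Lambda'(\alpha)+O(\omega^2)$. So there is $\alpha=\theta+O(\omega^2)$ for which $\Lambda(\alpha+i\omega)$ is real, and
$$\lambda(L):=-\Lambda(\alpha+i\omega)=-\Lambda(\theta)+\tfrac12\sigma^2\omega^2+O(\omega^4).$$

Let $Q_0$ be the generator of the unkilled walk. The function $e^{\alpha x}\sin\omega x$ is an eigenfunction of $Q_0$ with eigenvalue $-\lambda(L)$. It is nonpositive on $[-r,0]\cup[L,L+r]$. Hence
$$f(x)=e^{\alpha x}\sin(\omega x)\,1_{\{0<x<L\}}$$
satisfies $Q_0f\ge-\lambda(L)f$ on $\mathbb Z$.

This inequality is preserved by translations and maxima. The function $g(x)=\max_{k\ge0}f(x-k)$ vanishes for $x\le0$, so $Qg\ge-\lambda(L)g$. On $E$, it is nondecreasing and satisfies
$$\sin\omega\le g\le e^{\alpha L},\qquad g(x+1)\le2e^\alpha g(x).$$

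In particular, $P_tg\ge e^{-\lambda(L)t}g$ for every large $L$. Together with $P_t1(x)\le e^{\theta x+t\Lambda(\theta)}$, this gives $\lambda_0=-\Lambda(\theta)$.

By (7)–(9),
$$\lambda_N\le\lambda(L)+CLe^{\theta L}/N.$$
Taking $L=\lfloor(\log N-4\log\log N)/\theta\rfloor$ proves the upper bound.

*Step 2: the rightmost particle.* We show that, for every $\varepsilon>0$,

$$\mathbb P\Big(\max_i\xi^i>(1+\varepsilon)\theta^{-1}\log N\Big)\to0.\tag{10}$$

Every $\nu\in\mathcal Q$ has $\nu(\kappa)=\lambda_0$. Theorem 1(a) therefore gives $\mathbb E|m(\kappa)-\lambda_0|\to0$.

For $g(x)=e^{\theta x}$, we have $Qg\le-\lambda_0g$. So (7) and (8) give $\mathbb ER_g\to0$. An upward jump of the rightmost particle shows that $R_g\ge cw_g^2$. Hence $\mathbb Ew_g\to0$.

Fix $0<\gamma<\theta$. Put $\tilde g(x)=e^{\gamma x}$, $V=\log m(\tilde g)$ and $\eta=\lambda_0+\Lambda(\gamma)>0$. Then $w_{\tilde g}\le w_g$ and $Q\tilde g\ge\Lambda(\gamma)\tilde g-\kappa$. Choose $A$ with $\|\kappa\|_\infty e^{-A}\le\eta/2$. On $\{V>A\}$, (8) and (9) give
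$$\mathcal LV\ge\eta/2-|m(\kappa)-\lambda_0|-Cw_g-C/N .$$
By (7) and convexity,
$$0=\mathbb E\,\mathcal L(V-A)^+\ge\mathbb E[1_{\{V>A\}}\mathcal LV]\ge\tfrac\eta2\,\mathbb P(V>A)-o(1).$$
On $\{V\le A\}$, we have $\max_i\xi^i\le(A+\log N)/\gamma$. Taking $\gamma$ close to $\theta$ proves (10).

*Step 3: the lower bound.* Fix $0<\omega<\pi$, and now put $L=(1+\varepsilon)\theta^{-1}\log N$. Choose a smooth positive function $F$ on $\mathbb R$, constant outside a compact set, with $F(y)=\cos(\omega(y-\frac12))$ on $[0,1]$. Let $g(x)=e^{\theta x}F(x/L)$. Taylor's formula and $\Lambda'(\theta)=0$ give, uniformly in $x$,
$$\frac{Qg(x)}{g(x)}\le\frac{Q_0g(x)}{g(x)}=-\lambda_0+\frac{\sigma^2}{2L^2}\frac{F''}{F}(x/L)+O(L^{-3}).$$
The function $F''/F$ is bounded and equals $-\omega^2$ on $[0,1]$. Using (7), (8), (10) and $R_g\ge0$, we get
$$\lambda_N\ge\lambda_0+\frac{\sigma^2\omega^2-o(1)}{2L^2}.$$
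Let $N\to\infty$, and then $\omega\uparrow\pi$ and $\varepsilon\downarrow0$. ∎

## 6. A chain for which selection fails

We now prove Theorem 4. For $k\ge1$, put
$$n_k=2^{(k+3)!},\qquad\epsilon_k=2^{-k-4}n_k^{-1/2}.$$
On $E=\{1,2,\dots\}$, the chain jumps from $x\ge2$ to $x-1$ at rate $x$. From $1$, it is killed at rate $1$ and jumps to $n_k$ at rate $\epsilon_k$. It is irreducible and non-explosive. Comparison with the pure death process gives

$$\mathbb P_x(\tau\le t)\le(1-e^{-t})^x,\tag{11}$$

so (R) holds.

*Step 1: the minimal QSD.* For $0<\lambda<1$, put $h_\lambda(x)=\prod_{j=2}^x(1-\lambda/j)^{-1}$. This is the exponential moment of order $\lambda$ of the hitting time of $1$ from $x$. It satisfies
$$x^\lambda/2\le h_\lambda(x)\le x^\lambda,\qquad Qh_\lambda(x)=-\lambda h_\lambda(x)\quad(x\ge2).$$

For $h=h_{1/2}$, we have $\sum_k\epsilon_kh(n_k)\le1/16$, so $Qh\le-h/2$ everywhere. For $\lambda>1/2$, the series $\sum_k\epsilon_kh_\lambda(n_k)$ diverges. Hence $\lambda_0=1/2$.

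The equations $\nu Q=-\nu/2$ and $\nu(\{1\})=1/2$ determine $\nu$ recursively. Their solution is the probability measure with tails
$$\nu(\{x+1,x+2,\dots\})=\frac1{h(x)}\Big[\frac12-\sum_k\epsilon_k\big(h(n_k\wedge x)-1\big)\Big].$$
Minimality of the transition function gives $\nu P_t\le e^{-t/2}\nu$. Applied to $\kappa$, both sides have time integral $1$, so they agree at state $1$. Their total masses then agree, so equality holds everywhere. Thus $\mathcal Q=\{\nu\}$.

*Step 2: a precise lower bound on rebirths.* Put
$$\rho=\frac12+\frac k{(k+3)!},\qquad N=2^{-40}n_k^{\rho}=2^{k-40}n_k^{1/2},\qquad T=\log n_k .$$
All limits below are as $k\to\infty$.

For $j<k$ we have $n_j^{\rho-1/2}\le2$, so $\sum_{j\le k}\epsilon_jh_\rho(n_j)\le3/16$. If jumps to $n_j$ with $j>k$ are omitted, then $Qh_\rho\le-\rho h_\rho$ everywhere.

Take $S=\sum_ih_\rho(\xi^i)$. The omitted jumps contribute at most
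$$N\sum_{j>k}\epsilon_j\log(1+n_j)=o(1/T)$$
to $\mathcal L\log S$. Condition (7) holds for $\log S$, because $x(h_\rho(x)-h_\rho(x-1))=\rho h_\rho(x)$ and $\sum_j\epsilon_j\log(1+n_j)<\infty$. Applying (8) to the remaining transitions gives $\lambda_N\ge\rho-o(1/T)$.

Define $Y_s=(J_{s+T}-J_s)/N-\log N$. Then

$$\mathbb EY_0=T\lambda_N-\log N\ge40\log2-o(1).\tag{12}$$

*Step 3: the effect of one long jump.* Let $\zeta$ be the first time that a particle makes the jump $1\to n_k$ by its own motion. This time is finite by recurrence. We claim that

$$\mathbb P(Y_\zeta\ge4y)\le(2e+1)e^{-y}\qquad(y\ge0).\tag{13}$$

For $y\le T$, (11) gives $\mathbb P_{n_k}(\tau\le T-y)\le\exp(-e^y)\le e^{-y}$. By Lemma 11, the probability of at least $N(y+\log N)$ rebirths in $[\zeta,\zeta+T-y]$ is at most $2e\cdot e^{-y}$. The number of rebirths in the remaining time is dominated by a Poisson variable of mean $Ny$, which is at least $3Ny$ with probability at most $e^{-y}$. For $y>T$, the Poisson bound alone suffices. This proves (13), and in particular
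$$\mathbb EY_\zeta^+\le4(2e+1)<26 .$$

Deaths and jumps $1\to n_k$ occur at rates in the fixed ratio $1:\epsilon_k$. So $J_\zeta$ is geometric with mean $1/\epsilon_k=2^{44}N$. Since $Y_0\le Y_\zeta+J_\zeta/N$, both $Y_0^+$ and $Y_\zeta^+$ are bounded in $L^2$.

*Step 4: contradiction.* Suppose that $m^N\to\nu$ in probability along this sequence. Then $m^N(\kappa)\to1/2$ in $L^1$. The martingale $J_t/N-\int_0^tm_s^N(\kappa)\,ds$ has variance at most $t/N$. By stationarity, for both $s=0$ and $s=T$,
$$(J_{s+t}-J_s)/N\to t/2$$
in probability, locally uniformly in $t$.

Since $J_\zeta/N$ is tight, so is $\zeta$. Therefore
$$Y_\zeta-Y_0=\frac{J_{T+\zeta}-J_T}N-\frac{J_\zeta}N\longrightarrow0$$
in probability. The $L^2$ bounds now give $\limsup\mathbb EY_0\le\limsup\mathbb EY_\zeta^+\le26$. This contradicts (12), since $40\log2>27$. ∎
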